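# Möbius invariance of scaling limits for the critical long-range $\phi^4$ model in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the critical $\phi^4$ model on $\mathbb R^2$ with kinetic operator $(-\nabla^2)^{\alpha/2}$, for $3/2<\alpha<2$. We prove that all subsequential scaling limits of the field, taken with the long-range dimension $1-\alpha/2$, are invariant under the Möbius group. No small parameter is used, and neither convergence nor scale invariance is assumed. The proof is an invariance principle for the scaling flow, based on an entropy whose total dissipation is bounded uniformly up to the critical point. A limit is non-zero exactly when the infrared bound is saturated, up to a constant, along the subsequence. Saturation is predicted for $\alpha<7/4$ and is not proved here.

## 1. Introduction

The purpose of this paper is to treat conformal invariance at a critical point as a question of long-time behaviour, the time being the logarithm of the length scale. The mechanism is easy to see in finite dimensions. If a bounded curve solves $\dot x=-\nabla E(x)$, then $\int^\infty|\nabla E(x(t))|^2dt$ is finite, and so $\nabla E$ vanishes at every limit point. This is LaSalle's principle. We use its three ingredients in the form they take for curves of probability measures in [CGW]: compactness, finite dissipation and lower semicontinuity.

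Our curve is $r\mapsto\mathcal R_r\mathsf P$, the law of $r^\Delta\phi(r\,\cdot)$, where $\Delta=1-\alpha/2$ and $\mathsf P$ is the critical Gibbs measure with formal Hamiltonian
$$
c\iint\frac{(\phi(x)-\phi(y))^2}{|x-y|^{2+\alpha}}\,dx\,dy+\int\big(\lambda:\!\phi^4\!:+\,\mu:\!\phi^2\!:\big)\,dx .
$$
This is the field theory of the long-range Ising universality class. The quartic term is a square-integrable random variable precisely when $\alpha>3/2$. Its scaling limit is conjectured to be conformally invariant [PRRZ, Abd]. We recall the closest earlier work.

1. *Exponents.* The field is predicted to have dimension $\Delta$ and an interacting limit for $1<\alpha<7/4$ [FMN, Sak]. For lattice models the value of the dimension is proved in [LSW], at weak coupling and for $\alpha$ slightly above $1$.
2. *Conformal invariance.* Paulos, Rychkov, van Rees and Zan [PRRZ] derive it order by order in perturbation theory in $\alpha-1$, using an extension of the field to a higher-dimensional space. For long-range percolation, Hutchcroft [Hut] obtains estimates that are Möbius covariant up to constants.
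3. *Monotonicity.* For local theories, the physical route to conformal invariance goes through the $c$-theorem and its sum rule [Zam, Car, Pol]. Analogues for defects appear in [JO, CKR, SSS]. The identity (4.4) below is a rigorous instance of the sum rules in the last two papers.
4. *Vector operators.* The idea of excluding the remaining obstruction, an operator of spin one, by correlation inequalities appears in [DTW] for the short-range model.

We know of no earlier non-perturbative proof for this model. Three difficulties have to be overcome. First, there is no local stress tensor whose positivity would bound the dissipation. We bound it by a Harnack inequality in the variables $(\log R,\mu)$, where $R$ is the size of the system. Second, reflection positivity only controls observables separated by a line, and we remove this restriction by Carleman's maximum principle argument. Third, the generator of special conformal transformations receives a contribution from infinity, which we eliminate with reflection inequalities.

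The method does not give everything that is conjectured. We do not prove that the limit is unique, non-Gaussian or non-zero. In particular, the lower bound on the two-point function predicted for $\alpha<7/4$ remains open. For $\alpha>7/4$ the limit with this normalisation is expected to vanish. Lattice models and the range $\alpha\le3/2$ are not treated.

Section 2 contains the definitions, the assumptions and the main results. Section 3 proves the abstract result, and Section 4 verifies its assumptions for the $\phi^4$ model. Appendix A constructs the finite-volume measures.

## 2. Preliminaries and the main results

Fix $\alpha\in(3/2,2)$ and put $\nu=\alpha/2$, $\Delta=1-\nu\in(0,1/4)$. Let $\mathsf P_0$, with expectation $\mathbb E$, be the centred Gaussian law on $\mathcal S'(\mathbb R^2)$ with covariance $Q(x-y)=|x-y|^{-2\Delta}$. A Möbius map $\gamma$ acts by $\gamma^*\phi=|\gamma'|^\Delta\phi\circ\gamma$ and preserves $\mathsf P_0$.

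A *state* is a law on $\mathcal S'(\mathbb R^2)$ that is even and invariant under Euclidean isometries. We write $\langle\cdot\rangle$ for its expectation, $\langle\cdot\,;\cdot\rangle$ for covariances, and $S(\mathbf x)=\langle\phi(x_1)\cdots\phi(x_n)\rangle$.

**Definition 2.1.** A state is *Möbius invariant* if
$$S(x_1,\dots,x_n)=\prod_i|\gamma'(x_i)|^\Delta\,S(\gamma x_1,\dots,\gamma x_n)\quad\text{a.e.}$$
for all $n$ and all Möbius maps $\gamma$. The set of such states is $\mathcal E$. The *$\omega$-limit set* $\omega(\mathsf P)$ is the set of weak limit points of $\mathcal R_r\mathsf P$ as $r\to\infty$.

We extend $\phi$ to hyperbolic space $\mathbb H=\{X=(x,z):z>0\}$, with distance $d$, by
$$
\Phi(X)=\phi(p_X),\qquad p_X(y)=\frac\nu\pi\Big(\frac z{z^2+|x-y|^2}\Big)^{2-\Delta}.
$$
The extension of $\gamma^*\phi$ is $\Phi\circ\gamma$, where $\gamma$ acts isometrically on $\mathbb H$. As $z\to0$, $z^{-\Delta}p_X$ is an approximate identity. Moreover
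$$
\mathbb E\,\Phi(X)\Phi(Y)=\frac{\sinh\nu d}{\sinh d}.\tag{2.1}
$$
Indeed, both sides are smooth radial eigenfunctions of the hyperbolic Laplacian with the same eigenvalue and the same boundary behaviour.

Let $\mathcal A_r$ be the space of even complex polynomials in $\Phi$ and its partial derivatives at $(0,r)$, and let $\mathcal A$ be the linear span of all the $\mathcal A_r$. For $F\in\mathcal A$ put
$$F_r(\phi)=F(r^\Delta\phi(r\,\cdot)),\qquad F^x(\phi)=F(\phi(x+\cdot)).$$
We say that $F$ has *spin* $\ell$ if $F(\phi(e^{i\beta}\cdot))=e^{-i\ell\beta}F(\phi)$. Every $F$ is a finite sum of elements of definite spin. If a vector field $\xi$ generates Möbius maps $\gamma_\epsilon$, we set $L_\xi F=\frac d{d\epsilon}F(\gamma_\epsilon^*\phi)|_{\epsilon=0}$. This operator preserves each $\mathcal A_r$.

**Definition 2.2.** Let $H$ be a half-plane and $\theta$ the reflection in its boundary. Consider polynomials in the variables $\phi(f)$, $f\in C_c^\infty(H)$, and in $\Phi$ and its derivatives at points above $H$. Their *reflection form* is
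$$(F,F')=\langle\overline{\theta F}\,F'\rangle_\Gamma .$$
The subscript means that we sum over all ways of pairing some, possibly none, of the $\Phi$-factors of the first polynomial with $\Phi$-factors of the second. Each pair is replaced by the corresponding derivative of
$$\Gamma(X,Y)=\frac{e^{-\nu d}}{2\sinh d}.$$
For $F\in\mathcal A$ and $x\neq0$, $N_F(x)$ denotes the seminorm of $F-\langle F\rangle$ for the half-plane of points closer to $0$ than to $x$.

**Assumption 1.** Fix $C_0$. A state is *admissible* if the following hold.

**(A1)** $0\le S(\mathbf x)\le\sum_\pi\prod_{\{i,j\}\in\pi}C_0Q(x_i-x_j)$, the sum being over pairings. If $\mathbf x,\mathbf y$ have even lengths with sum $n$, then $|S(\mathbf x,\mathbf y)-S(\mathbf x)S(\mathbf y)|$ is at most $2^n$ times the corresponding sum over pairings with at least two pairs joining $\mathbf x$ to $\mathbf y$.

**(A2)** If $\mathbf x,\mathbf y$ lie in a half-plane with reflection $\theta$, then $S(\theta\mathbf x,\mathbf y)\le S(\mathbf x,\mathbf y)$.

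**(A3)** All reflection forms are non-negative.

By (A1), admissible states are determined by their moments and form a compact metrisable set, on which the moments of $\phi$ and $\Phi$ are continuous. This set is preserved by $\mathcal R_r$. The moments of $\Phi$ are real analytic on $\mathbb H^n$. Hence an admissible state is determined by its values on $\mathcal A_1$, and it is invariant under the flow of $\xi$ if $\langle L_\xi F\rangle=0$ for all $F\in\mathcal A_1$.

**Assumption 2.** An admissible state has *dissipation at most $c_*$* if there are

- a convex non-increasing function $\mathcal C\ge0$ on $(0,\infty)$ with $\int_0^\infty\rho^3\mathcal C(\rho)\,d\rho\le c_*$,
- a linear map $F\mapsto U_F\in C^\infty(\mathbb R^2)$ on $\mathcal A$, equivariant under rotations and vanishing on constants,

with the following properties.

**(B1)** $\int|x||U_F|<\infty$ and $\langle L_\xi F\rangle=\frac12\int U_F\operatorname{div}\xi$.

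**(B2)** For $F\in\mathcal A_r$ and a unit vector $\mathbf e$, the function $\zeta\mapsto U_F(\zeta\mathbf e)$ extends holomorphically to $|\zeta|<r/2$.

**(B3)** The reflection form on the translates $F^x$, $x\in H$, remains non-negative when we adjoin symbols $T(y)$, $y\in H$, with
$$(T(y),T(y'))=\mathcal C(|\theta y-y'|),\qquad(T(y),F^x)=U_F(\theta y-x).$$

**Theorem 2.3 (Invariance principle).** *Let $\mathsf P$ be a limit of admissible states with dissipation at most $c_*$. Then $\emptyset\ne\omega(\mathsf P)\subset\mathcal E$.*

We now define the model. For $R\geq1$ let $u_R=-\log(1+|x|^2/R^2)$. The metric $e^{2u_R}|dx|^2$ makes the plane a round sphere of area $\pi R^2$. We denote its area measure by $A$ and its chordal distance by $\rho$. Under $\mathsf P_0$, the field $\varphi=e^{-\Delta u_R}\phi$ has covariance $\rho^{-2\Delta}$. Set
$$
V=\int\big(\lambda:\!\varphi^4\!:+\,\mu:\!\varphi^2\!:\big)\,dA,\qquad d\mathsf P_{R,\mu}=\frac{e^{-V}}{\mathbb Ee^{-V}}\,d\mathsf P_0 .
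$$
This measure is invariant under the isometries of the sphere. Any $\lambda>0$ can be reduced to $1$ by a dilation, and $\lambda=1$ unless stated otherwise. The critical point is defined through the susceptibility:
$$
\chi_R(\mu)=\int\langle\varphi(0)\varphi(x)\rangle\,dA,\qquad\bar\chi=\sup_{R\ge1}\chi_R,\qquad\mu_c=\inf\{\mu:\bar\chi(\mu)<\infty\}.
$$

**Theorem 2.4.** *Let $3/2<\alpha<2$. Then $0\le\mu_c<\infty$, and the limits*
$$\mathsf P_\mu=\lim_{R\to\infty}\mathsf P_{R,\mu}\quad(\mu>\mu_c),\qquad\mathsf P_c=\lim_{\mu\downarrow\mu_c}\mathsf P_\mu$$
*exist. The two-point function $G_c$ of $\mathsf P_c$ satisfies $G_c\le C_0Q$ and $\int G_c=\infty$. The family $(\mathcal R_r\mathsf P_c)_{r\geq1}$ is relatively compact, and all its limit points as $r\to\infty$ are Möbius invariant.*

*The limit along a sequence $r_j$ has two-point function $aQ$, where $a=\lim_jr_j^{2\Delta}G_c(r_j)$. It is non-zero if and only if $a>0$.*

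## 3. Proof of the invariance principle

We prove Theorem 2.3 after four lemmas.

**Lemma 3.1.** *For $F\in\mathcal A_1$ there are $C,k$ such that, in every admissible state, $N_F(x)\le C|x|^{-k}$ for $|x|\le1$ and $N_F(x)\le C|x|^{-2\Delta}$ for $|x|\ge1$.*

*Proof.* At height $1$, each derivative of $p_X$ is bounded by a multiple of $p_X$. By (A1), the expectations occurring in $N_F^2$ are bounded. The derivatives of $\Gamma$ have power singularities, which gives the first estimate.

Let $|x|\ge1$. Then (2.1) is $O(|x|^{-2\Delta})$, and $\Gamma$ and its derivatives are smaller. Since $F$ is even, (A1) bounds $N_F^2$ by a sum of products, each containing at least two such factors. ∎

We shall use a spectral representation. Take $H=\{x_1>0\}$ and $F\in\mathcal A$ with $\langle F\rangle=0$. Put $\mathcal N_F(x)=\langle\overline{\theta F}F^x\rangle_\Gamma$. Translation invariance, (B3) and the Bernstein–Bochner theorem give, for $x_1>0$,
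$$
\big(\mathcal C(|x|),\,U_F(-x),\,\mathcal N_F(x)\big)=\int_{E\ge0}e^{-Ex_1+ipx_2}\,(d\varpi_{11},d\varpi_{12},d\varpi_{22})(E,p),\tag{3.1}
$$
where $(\varpi_{ij})$ is a non-negative matrix of tempered measures. The last component needs only (A3).

On the exponential, the angular derivative $\partial_\beta$ acts as $-i(p\partial_E+E\partial_p)$. Suppose that a function in (3.1) satisfies $\partial_\beta f=i\ell f$. By uniqueness of the transform, a Lorentz boost of rapidity $\vartheta$ multiplies its measure by $e^{\pm\ell\vartheta}$. The support is then boost invariant, so it lies in the cone $E\ge|p|$.

The role of the gradient in LaSalle's principle is played by
$$
\varepsilon(r)=\sup_{s>0}\ \min(s,s^{-\Delta})\sqrt{q(rs)},\qquad q(\rho)=\rho^4\mathcal C(\rho)\le4c_* .
$$

**Lemma 3.2.** *Under Assumption 2, $\int|U_{F_r}|\le C_F\,\varepsilon(r)$ for all $F\in\mathcal A$ and $r>0$.*

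*Proof.* The state $\mathcal R_r\mathsf P$ satisfies Assumption 2 with $r^4\mathcal C(r\,\cdot)$ and $r^2U_{F_r}(r\,\cdot)$. Also $\varepsilon(ar)\le C_a\varepsilon(r)$. We may therefore take $r=1$ and $F\in\mathcal A_1$.

By (3.1) and the Cauchy–Schwarz inequality, $U_F(\zeta\mathbf e)$ extends holomorphically to $\operatorname{Re}\zeta\neq0$, with
$$|U_F(\zeta\mathbf e)|\le\sqrt{\mathcal C(s)}\,N_F(\pm s\mathbf e),\qquad s=|\operatorname{Re}\zeta|.$$
By Lemma 3.1 this is at most $C\varepsilon(1)s^{-2-\Delta}$ for $s\ge1$, and at most $C\varepsilon(1)s^{-k-3}$ for $s\le1$. We take $k$ to be an integer. This controls the integral over $|x|\ge1/8$.

On the circle $|\zeta|=1/4$ we have $|\zeta^2+\frac1{16}|=s/2$. Thus $(\zeta^2+\frac1{16})^{k+3}U_F(\zeta\mathbf e)$ is bounded by $C\varepsilon(1)$ on this circle. It is holomorphic inside by (B2). The maximum principle gives $|U_F|\le C\varepsilon(1)$ on $|x|\le1/8$. ∎

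Let $\mathsf L=L_\xi$ be the complex combination of special conformal generators with $\frac12\operatorname{div}\xi=x_1-ix_2$. By rotation invariance, only the spin one component of $F$ contributes to $\langle\mathsf LF\rangle$. For such a component, $N_F(x)$ depends only on $|x|$.

**Lemma 3.3.** *Under Assumption 2, if $F\in\mathcal A$ has spin one and $s>0$, then*
$$|\langle\mathsf LF\rangle|\le s\int|U_F|+\pi\sqrt{2c_*}\;sN_F(s).$$

*Proof.* Write $U_F=e^{i\beta}v(\rho)$ in polar coordinates. By (B1), $\langle\mathsf LF\rangle=2\pi\int_0^\infty\rho^2v\,d\rho$. The part $\rho\le s$ gives the first term.

The measure $\varpi_{11}$ is boost invariant. It does not charge the rays $E=|p|>0$, because $dp/|p|$ is not locally finite at the origin. It has no atom at the origin, because $\mathcal C\to0$. Hence $\varpi_{11}=\varrho(dm)\,d\vartheta$ in the coordinates $(E,p)=m(\cosh\vartheta,\sinh\vartheta)$, $m>0$. With $K_n$ the modified Bessel functions,
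$$\mathcal C(\rho)=2\int K_0(m\rho)\,d\varrho,\qquad8\int m^{-4}d\varrho=\int\rho^3\mathcal C\,d\rho\le c_*.$$
Positivity of the matrix and covariance under boosts give a function $b$ such that
$$\varpi_{12}=b(m)e^{\pm\vartheta}\varpi_{11},\qquad\varpi_{22}\ge|b(m)|^2e^{\pm2\vartheta}\varpi_{11}.$$
Therefore $v(\rho)=-2\int bK_1(m\rho)\,d\varrho$ and $N_F(s)^2\ge2\int|b|^2K_2(ms)\,d\varrho$. We have $\int_s^\infty\rho^2K_1(m\rho)\,d\rho=s^2K_2(ms)/m$ and $K_2(y)\le2/y^2$. It follows that
$$
\Big|\int_s^\infty\rho^2v\,d\rho\Big|\le s^2N_F(s)\Big(2\int\frac{K_2(ms)}{m^2}\,d\varrho\Big)^{1/2}\le\sqrt{c_*/2}\;sN_F(s).\qquad∎
$$

The second term in Lemma 3.3 need not be small, since dissipation can escape to infinite scales when we pass to the limit $\mathsf P$. The next lemma removes it.

**Lemma 3.4.** *Consider an admissible, dilation invariant state. Suppose that $|\langle\mathsf LF\rangle|\le C_1sN_F(s)$ for all $s>0$ and all $F\in\mathcal A$ of spin one. Then $\langle\mathsf LF\rangle=0$ for all $F\in\mathcal A_1$.*

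*Proof. Step 1: a limiting form.* If $F$ has spin one, so does $\overline{\theta F}$, and $\partial_\beta\mathcal N_F=\pm2i\mathcal N_F$. Since $E\ge|p|$ in (3.1), we obtain $-(N_F^2)'(s)\ge2N_F(s)^2/s$. The quadratic forms $B_s(F)=s^2N_F(s)^2$ therefore decrease, as $s\to\infty$, to a form $B_\infty$. We have $|\langle\mathsf LF\rangle|^2\le C_1^2B_\infty(F)$.

Fix $F\in\mathcal A_1$ of spin one and put $F^{(r)}=F_r/r$. Dilation invariance gives
$$\langle\mathsf LF^{(r)}\rangle=\langle\mathsf LF\rangle,\qquad B_s(F^{(r)})=B_{s/r}(F),$$
and $B_\infty(F^{(r')},F^{(r)})$ depends only on $r/r'$. We claim that
$$
B_\infty(F^{(r')},F^{(r)})\to0\quad\text{as }r/r'\to0.\tag{3.2}
$$
Granting this, average $F^{(r)}$ over $n$ values of $r$ whose ratios tend to $0$ or $\infty$. This gives $|\langle\mathsf LF\rangle|^2\le C_1^2B_\infty(F)/n$ for every $n$, which proves the lemma.

*Step 2: truncation.* Let $r,r'\le1$. The form $B_1-B_\infty$ is non-negative, and its value at $F^{(r)}$ tends to $0$ as $r\to0$. Hence
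$$(B_1-B_\infty)(F^{(r')},F^{(r)})\to0\quad\text{as }r\to0.$$
Here $B_1$ is the reflection form of $\{x_1<1/2\}$.

Define $\tilde F_r$ by multiplying each test function in $F_r$ by a fixed radial cut-off, supported in $|x|<1/100$ and equal to $1$ near $0$. The discarded parts are bounded by $Cr^{2-\Delta}p_{(0,1)}$. The $\Gamma$-factors between $F_r$ and its reflection are $O(r^{4-2\Delta})$. Thus $F_r-\tilde F_r$ has reflection seminorm $O(r^{2-\Delta})$. Since $B_1(F^{(r)})\le B_1(F)$,
$$
\Big|B_1(F^{(r')},F^{(r)})-\frac1{rr'}\langle\overline{\theta\tilde F_{r'}}\,\tilde F_r\rangle\Big|\le C(r^{1-\Delta}+r'^{\,1-\Delta}).
$$
Step 3 shows that the expectation is $O(r^{1+2\Delta})$ for fixed $r'$. Letting $r\to0$ and then $r'\to0$ proves (3.2).

*Step 3: reflections.* Let $g(\mathbf y)$ be a smooth function of an even number of points, all within $1/50$ of $\mathbf e_1=(1,0)$. Put
$$I_g(\mathbf x)=\int g(\mathbf y)\big(S(\mathbf x,\mathbf y)-S(\mathbf x)S(\mathbf y)\big)\,d\mathbf y .$$
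Let the even tuple $\mathbf x$ lie in the disc of radius $a\le1/50$ about $0$. By (A1), $|I_g(\mathbf x)|\le C\|g\|_\infty w(\mathbf x)$. Here $w$ is the sum of $\prod Q(x_i-x_j)$ over partial pairings that leave at least two points unpaired. Moving a translation onto $g$ gives, for $|h|\le3a$,
$$
|I_g(\mathbf x+h\mathbf e_1)-I_g(\mathbf x)|\le C_g|h|\,w(\mathbf x).\tag{3.3}
$$

Let $n_\pm=-(1,\pm1)/\sqrt2$ and $h=2\sqrt2a$. Apply (A2) successively to the two lines $x\cdot n_\pm=a$, starting from $\mathbf x$. Do the same with the two lines $x\cdot n_\pm=-a$, starting from $-\mathbf x+h\mathbf e_1$. We get
$$S(-\mathbf x-h\mathbf e_1,\mathbf y)\le S(\mathbf x,\mathbf y)\le S(-\mathbf x+h\mathbf e_1,\mathbf y).$$
If $g^*\ge|g|$ is a function of the same type, this implies
$$|I_g(\mathbf x)-I_g(-\mathbf x-h\mathbf e_1)|\le I_{g^*}(-\mathbf x+h\mathbf e_1)-I_{g^*}(-\mathbf x-h\mathbf e_1).$$
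We use dyadic values of $a$, so that all these inequalities hold simultaneously almost everywhere. With (3.3) they give
$$|I_g(\mathbf x)-I_g(-\mathbf x)|\le C_g\max_i|x_i|\;w(\mathbf x).$$

Since $F$ has spin one, the kernels of $\tilde F_r$ are odd under $\mathbf x\mapsto-\mathbf x$. They are bounded by $C\prod p_{(0,r)}(x_i)$. The expectation in Step 2 is thus bounded by finitely many terms of the form
$$C_{r'}\int\max_i|x_i|\;w(\mathbf x)\prod_ip_{(0,r)}(x_i)\,d\mathbf x=O(r^{1+2\Delta}).$$
The last estimate follows by scaling. Each unpaired point contributes $r^\Delta$, and the first moment of $p_{(0,1)}$ is finite because $\alpha>1$. ∎

*Proof of Theorem 2.3.* Let $\mathsf P_j\to\mathsf P$ have dissipation kernels $\mathcal C_j$. These are convex and bounded by $4c_*\rho^{-4}$, so a subsequence converges locally uniformly to some $\mathcal C$. By Fatou's lemma, $\int\rho^3\mathcal C\le c_*$. Monotonicity gives
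$$q(\rho)\le16\int_{\rho/2}^\rho s^3\mathcal C(s)\,ds\to0\quad\text{as }\rho\to\infty.$$
Consequently $\varepsilon_j(r)\to\varepsilon(r)$ for each $r$, and $\varepsilon(r)\to0$ as $r\to\infty$.

The set $\omega(\mathsf P)$ is non-empty by compactness. Let $\mathsf P_*=\lim_n\mathcal R_{r_n}\mathsf P$. Apply (B1) and Lemmas 3.2 and 3.3 to $\mathcal R_{r_n}\mathsf P_j$, and let $j\to\infty$ and then $n\to\infty$. The choice $\xi=x$ shows that $\mathsf P_*$ is dilation invariant. Lemma 3.3 gives the hypothesis of Lemma 3.4, so $\langle\mathsf LF\rangle_*=0$ on $\mathcal A_1$. By complex conjugation the same holds for the other special conformal generator. Together with Euclidean isometries and dilations, these generate the Möbius group. ∎

## 4. Application to the long-range $\phi^4$ model

We work with $\mathsf P_{R,\mu}$, allowing $0<\lambda\le1$, and also $\lambda=0$ when $\mu>0$. Integrals and convolutions on the sphere are with respect to $A$. A cap of chordal radius $\rho$ has area $\pi\rho^2$. Write
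$$G(\rho)=\langle\varphi(x)\varphi(y)\rangle,\qquad\sigma=\langle:\!\varphi^2\!:(x)\rangle,\qquad\chi=\chi_R(\mu).$$

Appendix A shows that expectations are smooth in the couplings when $\lambda>0$, and continuous at $\lambda=0$. Covariances of Wick powers are given by integrable kernels, continuous off the diagonal. The appendix also transfers the following inequalities from even lattice $\phi^4$ ferromagnets.

**(I1)** Moments of the field, and covariances of its monomials, are non-negative (Griffiths [GJ, §4.1]). In particular, moments are non-increasing in $\mu$.

**(I2)** The bounds (A1) hold with the two-point function in place of $C_0Q$. These are Newman's Gaussian inequality [New] and its combination with [GJ, Corollary 4.3.3].

**(I3)** The fourth cumulant satisfies $0\le-u_4(x_1,\dots,x_4)\le24\lambda\int\prod_iG(x_i,y)\,dA(y)$. These are Lebowitz's inequality and the first skeleton inequality of [BFS].

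**(I4)** Property (A2) holds for lines through the origin [MMS, Heg].

### 4.1. Reflection positivity and the infrared bound

**Lemma 4.1.** *For every hemisphere, the reflection form of $\mathsf P_{R,\mu}$ is non-negative. Wick powers supported in the hemisphere may be included as factors.*

*Proof.* After a rotation, the hemisphere is $H=\{x_1>0\}$. By (2.1) and [GR, 6.522.3],
$$
\mathbb E\,\Phi(X)\Phi(X')+\Gamma(X,X')=\frac{e^{\nu d}}{2\sinh d}=zz'\int_0^\infty J_{-\nu}(mz)J_{-\nu}(mz')K_0(m|x-x'|)\,m\,dm .
$$
This kernel is reflection positive, because each massive Green function $K_0(m|\cdot|)$ is. The variables $\phi(f)$ are limits of $z^{-\Delta}\int f(x)\Phi(x,z)\,dx$, and their $\Gamma$-factors vanish in the limit.

By the Schur product theorem, the form of $\mathsf P_0$ is therefore non-negative on the span of exponentials of linear expressions in $\phi$ and $\Phi$. By differentiation and density, it is non-negative on polynomials in $\Phi$ whose coefficients are $L^4$ functionals of $\phi|_H$. Finally, $e^{-V}=e^{-V_H}\,\theta e^{-V_H}$, where $V_H$ is the integral over $H$. ∎

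For real Wick polynomials $O,O'$, let $\mathcal C_{OO'}(\rho)$ be their covariance kernel. Lemma 4.1 shows that $\mathcal C_{OO}\ge0$ and
$$
|\mathcal C_{OO'}|^2\le\mathcal C_{OO}\,\mathcal C_{O'O'}.\tag{4.1}
$$
It also shows that $\mathcal C_{OO}$ is log-convex in the angle along a great circle. Being symmetric about the antipode, it is non-increasing in $\rho$. In particular,
$$
\pi\rho^2G(\rho)\le\chi.\tag{4.2}
$$

We write $\hat G_\ell$ for the eigenvalue of an invariant kernel on spherical harmonics of degree $\ell$, so that $\hat G_0=\chi$. Let $\operatorname{tr}=(\pi R^2)^{-1}\sum_\ell(2\ell+1)$. On the sphere, $Q$ stands for $\rho^{-2\Delta}$. The Funk–Hecke formula gives $\hat Q_\ell\asymp R^\alpha(1+\ell)^{-\alpha}$. Put $M=2\mu+12\lambda\sigma$.

**Lemma 4.2.** *If $\chi\le\hat Q_0$, then*
$$0\le M\le2\mu,\qquad0\le-\sigma\le C(1+\mu)^{2\Delta/\alpha},\qquad G\le C_0Q,$$
*with constants depending only on $\alpha$.*

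*Proof.* Let $\Sigma$ be the covariance kernel of $4\lambda:\!\varphi^3\!:+\,2\mu\varphi$. Two Gaussian integrations by parts give
$$\hat G_\ell=\hat Q_\ell+\hat Q_\ell^2(\hat\Sigma_\ell-M).$$
The kernel $\Sigma$ is positive definite, and it is pointwise non-negative by Lemma 4.1. Hence $0\le\hat\Sigma_\ell\le\hat\Sigma_0$. The hypothesis says that $\hat\Sigma_0\le M$. Thus $M\ge0$ and
$$0\le\hat Q_\ell-\hat G_\ell\le\min(\hat Q_\ell,M\hat Q_\ell^2).$$
Since $\sigma=\operatorname{tr}(\hat G-\hat Q)$, we get $\sigma\le0$, then $M\le2\mu$, and then the bound on $\sigma$. For the last assertion, test $\hat G\le\hat Q$ on the indicator of a cap of radius $\rho/2$ and use the monotonicity of $G$. ∎

As $\hat Q_0\to\infty$ with $R$, the lemma applies for large $R$ whenever $\bar\chi(\mu)<\infty$. In particular $\mu_c\ge0$.

### 4.2. The entropy and its dissipation

Changing $u_R$ to $u_R+\epsilon f$, with $\phi$ fixed, changes $-V$ by $\epsilon\int fT\,dA$ to first order, where
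$$T=-(2-4\Delta)\lambda:\!\varphi^4\!:-\,\alpha\mu:\!\varphi^2\!:.$$
With $R=e^t$, define
$$W(t,\mu)=\log\mathbb Ee^{-V},\qquad\mathcal S=\partial_tW-2W,\qquad\mathcal D=\partial_t\mathcal S.\tag{4.3}$$

**Lemma 4.3.** *We have*
$$
\mathcal D=2\pi\int\rho^2\,\mathcal C_{TT}\,dA\ge0,\tag{4.4}
$$
$$
|\partial_\mu\mathcal S|\le2\chi\sqrt{\mathcal D}.\tag{4.5}
$$

*Proof.* By the dilation invariance of $\mathsf P_0$, increasing $t$ by $\epsilon$ has the same effect on $W$ as adding $\epsilon$ to $u_R$. By homogeneity of the sphere,
$$\partial_tW=\pi R^2\langle T(0)\rangle,\qquad\partial_\mu W=-\pi R^2\sigma.$$
At the origin $\varphi=\phi$ for every $R$, and $\partial_tu_R=2\rho(0,\cdot)^2/R^2$. For a Wick polynomial $O$, it follows that
$$\partial_t\langle O(0)\rangle=2R^{-2}\int\rho^2\,\mathcal C_{TO}\,dA.$$
The choice $O=T$ gives (4.4). The choice $O=\;:\!\varphi^2\!:$ gives
$$\partial_\mu\mathcal S=-\pi R^2\partial_t\sigma=-2\pi\int\rho^2\,\mathcal C_{TO}\,dA.$$
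For this $O$, (I3) gives $\mathcal C_{OO}\le2G^2$. By (4.1) and (4.2),
$$(\partial_\mu\mathcal S)^2\le4\pi\,\mathcal D\int\rho^2G^2\le4\chi^2\mathcal D.\qquad∎$$

We next estimate $\mathcal S$ at large mass, using the continuity method of [BFS].

**Lemma 4.4.** *There are $\mu_1\ge1$ and $C$ such that, for $\mu\ge\mu_1$ and $R\ge1$,*
$$\chi\le1/\mu,\qquad\mathcal S(t,\mu)\le C\big(1+t+\log\mu+R^2\mu^{(8\Delta-2)/\alpha}\big).$$

*Proof.* Let $m=\mu^{1/\alpha}$, and let $\lambda$ vary in $[0,1]$. One integration by parts and (I3) give
$$
(\hat Q_\ell^{-1}+M)\hat G_\ell=1+\hat\Psi_\ell,\qquad0\le\Psi\le96\,G^3*G,\tag{4.6}
$$
where $\Psi(x,y)=-4\lambda u_4(x,x,x,y)$.

Suppose that $\chi\le(\hat Q_0^{-1}+\mu/2)^{-1}$. Lemma 4.2 and (4.2) give
$$|\sigma|\le Cm^{2\Delta},\qquad\int G^k\le Cm^{2k\Delta-2}\quad(k=2,3,4).$$
For large $\mu$ we then have $M-96\int G^3\ge\mu$. So (4.6) at $\ell=0$ improves the hypothesis to $\chi\le(\hat Q_0^{-1}+\mu)^{-1}$. The hypothesis holds at $\lambda=0$, and by continuity it holds on $[0,1]$.

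Let $W^0,\mathcal S^0,\sigma^0$ refer to $\lambda=0$. Compare (4.6) with its version at $\lambda=0$, using
$$\operatorname{tr}(\hat Q^{-1}+\mu)^{-2}\le Cm^{4\Delta-2},\qquad|M-2\mu|\le Cm^{2\Delta},\qquad\|\Psi\|_{L^2}\le Cm^{8\Delta-3}.$$
This gives $|\sigma-\sigma^0|\le Cm^{6\Delta-2}$. By (I3), $|\langle:\!\varphi^4\!:\rangle-3\sigma^2|\le24\int G^4$. Integrating $\partial_\lambda W=-\pi R^2\langle:\!\varphi^4\!:\rangle$ over $[0,1]$, we find
$$
W=W^0-3\pi R^2(\sigma^0)^2+O(R^2m^{8\Delta-2}).\tag{4.7}
$$

At $\lambda=0$ we have $\mathcal C_{TT}=2\alpha^2\mu^2G^2$ and $\chi\le1/(2\mu)$. Hence $\partial_t\mathcal S^0\le\alpha^2$, by (4.2) and (4.4). Since $W^0$ depends only on $\mu R^\alpha$, it follows that $\mathcal S^0\le C(1+t+\log\mu)$. By (4.5),
$$\big|(\partial_t-2)\big(\pi R^2(\sigma^0)^2\big)\big|=2|\sigma^0\,\partial_\mu\mathcal S^0|\le Cm^{2\Delta}/\mu\le C.$$
Insert (4.7) into the identity
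$$e^{-2}W(t+1)-W(t)=\int_0^1e^{-2s}\mathcal S(t+s)\,ds.$$
As $\mathcal S$ is non-decreasing in $t$, the bound follows. ∎

In particular $\mu_c\le\mu_1$. The next proposition carries this bound to all $\mu>\mu_c$ with the same constant.

**Proposition 4.5.** *There is $c_1$, depending only on $\alpha$, such that for every $\mu>\mu_c$*
$$\limsup_{t\to\infty}\frac1t\int_0^t\mathcal D(s,\mu)\,ds\le c_1 .$$

*Proof.* We integrate (4.5) along a path, as in the Li–Yau proof of the Harnack inequality. For a Lipschitz path $\mu(s)$,
$$\frac d{ds}\mathcal S(s,\mu(s))\ge\mathcal D-2\bar\chi|\dot\mu|\sqrt{\mathcal D}\ge-(\bar\chi\dot\mu)^2 .$$
Let $N=4\alpha/(2-8\Delta)$. Join $\mu$ to $e^{Nt}$ during the interval $[t,2t]$, keeping $\bar\chi\dot\mu$ constant. For large $t$, Lemma 4.4 gives
$$
\mathcal S(t,\mu)\le\mathcal S(2t,e^{Nt})+\frac1t\Big(\int_\mu^{e^{Nt}}\bar\chi\Big)^2\le C(1+t)+\frac{(C_\mu+Nt)^2}t .
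$$
Divide by $t$ and let $t\to\infty$. The constant $C_\mu$ disappears. ∎

### 4.3. The infinite-volume limit

**Proposition 4.6.** *For $\mu>\mu_c$, the limit $\mathsf P_\mu$ exists, is admissible, and has dissipation at most $c_*=(c_1+1)/4\pi^2$.*

*Proof.* In this proof $R$ is large, and constants may depend on $\mu$ and $F$. By Lemma 4.2 and (I2), the measures $\mathsf P_{R,\mu}$ satisfy (A1). For a polynomial $F$ in $\Phi$ and its derivatives, put $U_F^R(x)=\langle T(x);F\rangle$.

*Step 1: a local bound.* Proposition 4.5 gives $|\mathcal S|\le C(1+t)$. By (4.3), $|W|+|\partial_tW|\le CR^2$. As $\sigma$ is bounded, the identity $\partial_tW=\pi R^2\langle T\rangle$ shows that $\langle:\!\varphi^4\!:\rangle$ is bounded. Now
$$
\mathcal D+2\partial_tW=\partial_t^2W=\pi R^2\Big(\int\mathcal C_{TT}-(2-4\Delta)^2\langle:\!\varphi^4\!:\rangle-\alpha^2\mu\sigma\Big).
$$
Hence $\int\mathcal C_{TT}\le C(1+\mathcal D)$. Since $\mathcal C_{TT}\ge0$, this bounds the covariance operator of $T$ on $L^2(A)$. By duality,
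$$
\|U_F^R\|_{L^2(A)}^2\le C_\mu(1+\mathcal D)\langle|F|^2\rangle.\tag{4.8}
$$

*Step 2: a tail bound.* Let $F\in\mathcal A_r$ and $\rho=\rho(0,x)$. As a test function for $\varphi$, $p_{(0,r)}$ is bounded by $C(1+\rho)^{-2-\alpha}$. Let $\theta$ be the reflection of the sphere exchanging $0$ and $x$. By (4.2), the covariance of $\Phi(0,r)$ with its reflection is at most $C\rho^{-2}$ for $\rho\geq1$. The $\Gamma$-factors obey the same bound.

As in Lemma 3.1, (I2) bounds the reflection seminorm of $F-\langle F\rangle$ by $C\rho^{-2}$. Lemma 4.1 gives $|U_F^R|\le C\rho^{-2}\sqrt{\mathcal C_{TT}}$, and therefore
$$
\int_{\rho>L}\rho\,|U_F^R|\,dA\le C\sqrt{\mathcal D}/L\qquad(L\ge1).\tag{4.9}
$$

*Step 3: convergence.* By (4.8), (4.9) and $\rho\le R$,
$$|\partial_t\langle F\rangle|=2R^{-2}\Big|\int\rho^2U^R_F\,dA\Big|\le Ce^{-t}(1+\sqrt{\mathcal D}).$$
This is integrable in $t$ by Proposition 4.5. All limit points of $\mathsf P_{R,\mu}$ thus agree on $\mathcal A_1$, so they coincide.

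In complex notation, the rotations $x\mapsto(x+a)/(1-\bar ax/R^2)$ of the sphere converge to translations. Hence $\mathsf P_\mu$ is a state. It inherits (A1). It satisfies (A2) and (A3) by (I4), Lemma 4.1 and translation invariance.

*Step 4: Assumption 2.* Choose $R_j\to\infty$ with $\mathcal D\le c_1+1$. Along a subsequence, $\mathcal C_{TT}$ converges locally uniformly to a convex non-increasing function $\mathcal C$. Since $dA=2\pi\rho\,d\rho$, (4.4) gives $\int\rho^3\mathcal C\le c_*$.

By (4.8) and a diagonal argument, we may also assume that $U_F^{R_j}$ converges weakly in $L^2_{\rm loc}$ for every polynomial $F$ in $\Phi$ and its derivatives. The limits satisfy $\|U_F\|_{L^2}^2\le C_\mu\langle|F|^2\rangle$ and are equivariant under Euclidean isometries. In particular, derivatives of $U_F$ correspond to derivatives of $x\mapsto F^x$, so $U_F$ is smooth. Property (B3) is the limit of Lemma 4.1, applied to $T-\langle T\rangle$.

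For $F\in\mathcal A_r$, the test functions in $F^{\zeta\mathbf e}$ extend holomorphically to $|\zeta|\le r/2$, where they are bounded by $Cp_{(0,r)}$. Cauchy's estimates and the embedding $H^2\subset C^0$ give (B2).

Finally, the law of $\gamma^*\phi$ under $\mathsf P_{R,\mu}$ is obtained by replacing $u_R$ with $u_R\circ\gamma+\log|\gamma'|$. Differentiating gives
$$\langle L_\xi F\rangle=\int\big(\xi\cdot\nabla u_R+\tfrac12\operatorname{div}\xi\big)U_F^R\,dA.$$
For $\xi=x$ the weight is $1-2\rho^2/R^2$. For $\xi=2(b\cdot x)x-|x|^2b$ it is $2b\cdot x/(1+|x|^2/R^2)$. Both are bounded by $C(1+\rho)$ and converge locally uniformly to $\frac12\operatorname{div}\xi$. By (4.9) we may pass to the limit. For Euclidean generators both sides of (B1) vanish. This proves (B1). ∎

### 4.4. The critical state

*Proof of Theorem 2.4.* We have seen that $0\le\mu_c\le\mu_1$. By (I1), the moments of $\mathsf P_\mu$ increase as $\mu\downarrow\mu_c$. They are bounded by (A1), so $\mathsf P_c$ exists and is admissible. Proposition 4.6 and Theorem 2.3 give $\omega(\mathsf P_c)\subset\mathcal E$.

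A dilation invariant two-point function has the form $aQ$. The formula for $a$ follows because $G_c$ is monotone.

It remains to prove that $\int G_c=\infty$. We first show that $\chi_R(\mu)$ converges to the susceptibility of $\mathsf P_\mu$. Let $P_\ell$ be the Legendre polynomial evaluated at the cosine of the angle from $0$, and put
$$\delta_\ell=\hat G_0-\hat G_\ell=\int(1-P_\ell)G.$$
For $\mu\geq\mu_1$, (4.6) gives
$$\Big(M-96\int G^3\Big)\delta_\ell\le\frac\chi{\hat Q_\ell}+96\chi\int(1-P_\ell)G^3 .$$
Since $1-P_\ell\le C\ell^2\rho^2/R^2$, we obtain $\delta_\ell\le C(\ell/R)^\alpha$ for $1\le\ell\le R$.

By (I3), $-\partial_\mu G\le2G*G$, and hence $-\partial_\mu\delta_\ell\le4\bar\chi\delta_\ell$. The same bound on $\delta_\ell$ therefore holds for every $\mu>\mu_c$, with a constant depending on $\mu$. By Laplace's integral formula, the average of $P_\ell$ over $1\le\ell\le R/L$ is at most $1/2$ when $\rho\ge CL$. Thus
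$$\int_{\rho\ge CL}G\le C_\mu L^{-\alpha}$$
uniformly in $R$, which gives the claimed convergence.

Finally, (I3) gives $\partial_\mu(1/\chi_R)\le2$. If $\lim_R\chi_R(\mu)$ were smaller than $1/(2(\mu-\mu_c))$, then $\bar\chi$ would be finite somewhere below $\mu_c$. So the susceptibility of $\mathsf P_\mu$ diverges as $\mu\downarrow\mu_c$, and $\int G_c=\infty$. ∎

## Appendix A. The finite-volume measures

Since $8\Delta<2$, the Wick powers of order at most four, smeared with bounded functions on the sphere, belong to every $L^p(\mathsf P_0)$, $p<\infty$.

Let $\phi_\epsilon$ be the Gaussian field on $\epsilon\mathbb Z^2$ whose inverse covariance is the appropriate multiple of $(-\nabla_\epsilon^2)^{\alpha/2}$. We use the following consequences of subordination to the simple random walk (see [Sla, §2]).

- The couplings are ferromagnetic and comparable to $|x-y|^{-2-\alpha}$. They decrease when $y$ is reflected away from $x$ in a coordinate axis.
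- The covariance is at most $C(\epsilon+|x|)^{-2\Delta}$, and it converges to $Q$.

The field and its Wick powers of order at most four then converge jointly, with all moments, by the usual argument of [GRS]. What is needed in addition is uniform integrability. We prove it by a variational argument in the spirit of [BG]. For a construction on the torus, see [STX].

**Lemma A.1.** *Let $\Lambda=\{\delta\le|x|\le L\}$ with $0\le\delta\le L/2$. Let $a,b$ be functions with $B^{-1}\le a\le B$ and $|b|\le B$. Write $\int$ for $\epsilon^2\sum_{\Lambda\cap\epsilon\mathbb Z^2}$. For small $\epsilon$,*
$$\mathbb E\exp\Big(-\int\big(a:\!\phi_\epsilon^4\!:+\,b:\!\phi_\epsilon^2\!:\big)\Big)\le C(L,B).$$

*Proof.* Call the integral $V_\epsilon$, and let $\|\cdot\|$ be the Cameron–Martin norm. The Gibbs variational principle and Talagrand's transport inequality [Tal] give
$$\log\mathbb Ee^{-V_\epsilon}\le\mathbb E\sup_v\big(-V_\epsilon(\phi_\epsilon+v)-\tfrac12\|v\|^2\big).$$
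Put $Z=\|v\|^2+\int v^4$. Choose $\kappa\in(3\Delta/\nu,1)$, which is possible because $\Delta<1/4$. After expanding $V_\epsilon(\phi_\epsilon+v)$, Young's inequality reduces the lemma to the estimate
$$
\Big|\int\eta\,v^j\Big|\le\Xi\,\big(1+Z^{(3+\kappa)/4}\big).\tag{A.1}
$$
Here $1\le j,k\le3$, $\eta$ is $a:\!\phi_\epsilon^k\!:$ or $b\phi_\epsilon$, and $\Xi$ must have uniformly bounded moments of all orders.

Let $k_n(x,\cdot)$ be the uniform probability density on $\Lambda\cap B(x,2^{-n})$, and let $A_n$ be the associated averaging operator. It is the identity once $2^{-n}<\epsilon$. For smaller $n$,
$$
\int\eta\,(A_{n+1}-A_n)v^j=\iint\eta_n(y,y')\big(v^j(y)-v^j(y')\big),
$$
where $\eta_n(y,y')=\int\eta(x)k_{n+1}(x,y)k_n(x,y')$.

Use the measure $4^n\,dy\,dy'$ on $\{|y-y'|\le2^{1-n}\}$, which has bounded mass. By hypercontractivity, $4^{-n}\eta_n(y,y')$ has norm $O(2^{3n\Delta})$ in every $L^p(\mathbb E)$. The lower bound on the couplings gives $\|v(y)-v(y')\|_2\le C2^{-n\nu}\|v\|$. Interpolation with $L^4$ and Hölder's inequality yield
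$$\|v^j(y)-v^j(y')\|_{4/(j+\kappa)}\le C2^{-n\nu\kappa}Z^{(j+\kappa)/4}.$$
Since $\nu\kappa>3\Delta$, we can sum over $n$. The term $\int\eta A_0v^j$ is bounded directly by Hölder's inequality. This proves (A.1). ∎

Fatou's lemma gives the same bound in the continuum. Split the sphere into two hemispheres, invert the outer one, and apply the Cauchy–Schwarz inequality. This shows that $e^{-V}\in L^p(\mathsf P_0)$ for all $p<\infty$. The bound is uniform when $V$ is restricted to large discs, and when its coefficients vary in bounded sets with the quartic coefficient bounded away from zero. This justifies differentiation in the couplings. For $\mu>0$, Hölder's inequality extends the bound to $0\le\lambda\le1$.

It follows that $\mathsf P_{R,\mu}$ is a limit of even lattice $\phi^4$ ferromagnets. One lets the lattice volume tend to infinity, then $\epsilon\to0$, and then the disc carrying the potential exhaust the plane. This gives (I1)–(I4) for the field itself.

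To treat coinciding points, remove each field or Wick power by Gaussian integration by parts. The correlations of any number of fields, or of two Wick powers, become finite sums of products of $Q$'s multiplied by expectations of derivatives of $e^{-V}$. These derivatives involve the variables $\int Q(x_1,\cdot)\cdots Q(x_i,\cdot):\!\varphi^k\!:dA$ with $i+k\le4$. Since $8\Delta<2$, these variables depend continuously on $x_1,\dots,x_i$ in every $L^p$, $p<\infty$.

The kernels are therefore integrable and continuous off the diagonals, and $G-Q$ is continuous. The same formulas hold on the lattice and converge, dominated by the corresponding products of $1+Q$. Hence (I3) remains valid at coinciding points, in the forms used in Section 4.
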